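\documentclass[12pt, oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{palatino}
\usepackage{amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\OC}{\mathcal{O}_{C}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\Pri}{\mathbf{\Delta}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Laz}{\mathbb{L}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\Ga}{\widehat{\mathbf{G}}_{a}}
\newcommand{\bZ}{\mathbf{Z}}
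\newcommand{\bF}{\mathbf{F}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HP}{\mathrm{HP}}
\newcommand{\FG}{\mathrm{FG}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Map}{\operatorname{Maps}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\iHom}{\underline{\operatorname{Hom}}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\spc}{\operatorname{spec}}

\title{Elliptic Loop Spaces and Prismatic Cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an integral $p$-adic comparison theorem between the algebraic cohomology theories defined by loop spaces of formal groups and the complex oriented theories of topology. They are linked by \emph{prismatic cobordism}, an $E_\infty$-ring valued refinement of prismatic cohomology which we construct. On a smooth proper scheme over $\OC$, its \'etale specialization is the complex cobordism of the generic fibre, and its de Rham specialization is the Tate construction on the loop space of the universal formal group. In particular, the algebraic elliptic cohomology of the special fibre, formed with a supersingular curve, bounds the Morava $K(2)$-theory of the generic fibre.
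\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Two rather different objects go by the name of elliptic cohomology. One belongs to stable homotopy theory. The other is obtained by a Tate construction from functions on the \emph{elliptic loop space} of Bouaziz and Khan \cite{BK1,BK2}. In this paper we show that, for schemes, they are two specializations of a single theory.

We fix a prime $p$ and put $k=\overline{\bF}_p$, $W=W(k)$ and $K=W[1/p]$. Let $C$ be the completed algebraic closure of $K$, and fix an isomorphism $C\simeq\bC$. As usual $\Ainf=W(\OC^\flat)$, the element $\xi$ generates the kernel of $\Ainf\to\OC$, and $\mu=[\epsilon]-1$.

\subsection{Rational and trigonometric comparison theorems}

Each kind of $1$-dimensional group has a topological and an algebraic cohomology theory attached to it:
\begin{enumerate}
\item for $\mathbf{G}_a$, singular cohomology and de Rham cohomology;
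\item for $\mathbf{G}_m$, complex K-theory and periodic cyclic homology;
\item for an elliptic curve, the two theories just mentioned.
\end{enumerate}
On schemes of characteristic zero the three algebraic theories coincide \cite{BK1}. A comparison which distinguishes the three cases must therefore be integral.

In case (i) it is due to Bhatt, Morrow and Scholze \cite{BMS1}. To a smooth proper scheme $X$ over $\OC$ they attach a perfect complex $\Pri_X$ of $\Ainf$-modules, now called prismatic cohomology. It becomes \'etale cohomology when $\mu$ is inverted, and de Rham cohomology modulo $\xi$. In case (ii) the same role is played by topological periodic cyclic homology \cite{BMS2}. Our goal is to treat case (iii), and we do so by treating all formal groups at once.

\subsection{Loop spaces of formal groups}

Let $\Gh$ be a $1$-dimensional formal group with Cartier dual $G$. Following \cite[\S 6.3]{MRT}, the $\Gh$-loop space of an affine scheme $X$ is $\Map(BG,X)$. These glue in the Zariski topology. We write $\HH^{\Gh}(X)$ for the functions on the result, and $\HP^{\Gh}(X)$ for their Tate construction under loop rotation. When $\Gh=\widehat{E}$ we obtain the elliptic loop space of $X$, its elliptic Hodge cohomology, and its algebraic elliptic cohomology.\footnote{Outside characteristic zero one must choose between animated rings, as in \cite{MRT}, and $E_\infty$-rings, as in \cite{BK2}. We use animated rings throughout, and claim nothing about the spectral variant.}

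Let $\Laz=\bZ_{(p)}[a_1,a_2,\ldots]$ be the $p$-local Lazard ring, with graded pieces $\Laz_c=\pi_{2c}\MU_{(p)}$. Over $\OC\otimes\Laz$ the universal formal group is homogeneous, so its periodic theory is graded by weight. We write $\HP_0(X)$ for the $p$-completed part of weight zero. It is filtered, with layers $\dR_{X/\OC}[2c]\otimes\Laz_c$.

\subsection{Prismatic cobordism}

\subsubsection{Statements}

\begin{theorem}\label{thmA}
There is a Zariski sheaf of $p$-complete $E_\infty$-rings $A\mapsto\MU_\Pri(A)$ on animated $W$-algebras, with a complete multiplicative filtration whose layers are
\[ \gr^c\MU_\Pri(A)\simeq\Pri_A\{c\}[2c]\otimes\Laz_c,\qquad c\geq0. \]
\end{theorem}

Here $\Pri_A$ is absolute prismatic cohomology. In particular $\pi_*\MU_\Pri(\OC)\simeq\Ainf\otimes\MU_*$. Writing down the layers is of course trivial. The point is that they are glued correctly, as the next theorem shows.

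\begin{theorem}\label{thmB}
Let $X$ be smooth and proper over $\OC$.
\begin{enumerate}
\item $\MU_\Pri(X)$ is a perfect $\MU_\Pri(\OC)$-module, whose base change to $\Ainf$ is $\Pri_X$.
\item \emph{(\'Etale comparison.)} There are natural isomorphisms
\[ \pi_i\big(\MU_\Pri(X)[1/\mu]^\wedge_p\big)\simeq\MU^{-i}(X(\bC))\otimes W(C^\flat). \]
\item \emph{(De Rham comparison.)} There is a natural equivalence
\[ \MU_\Pri(X)/\xi\simeq\HP_0(X), \]
which is $\Ainf$-linear on homotopy groups.
\end{enumerate}
Parts (ii) and (iii) remain true if all theories are divided by any set of the generators $a_i$.
\end{theorem}

\subsubsection{Example: supersingular curves}

Semicontinuity over $\OC^\flat$ now has the following consequence.

\begin{corollary}\label{corC}
Let $X$ be smooth and proper over $\OC$, and let $\Gh$ be a formal group of finite height $h$ over $k$. Then
\begin{align*}
\dim_{K(h)_*}K(h)^{\mathrm{even}}(X(\bC))&\leq\dim_k\pi_0\HP^{\Gh}(X_k),\\
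\dim_{K(h)_*}K(h)^{\mathrm{odd}}(X(\bC))&\leq\dim_k\pi_1\HP^{\Gh}(X_k).
\end{align*}
\end{corollary}

We actually prove an inequality in each degree, for connective Morava K-theory. For a supersingular curve $E$, the corollary bounds $K(2)^*(X(\bC))$ by an invariant of the elliptic loop space of $X_k$. If that invariant is even, for instance, then the Lubin--Tate theory of $\widehat{E}$ is even and free on $X(\bC)$, by \cite[Prop.~8.4]{HS}. Once $h$ is large compared to $\dim X$, we recover the inequality of \cite{BMS1} between singular and de Rham cohomology.

\subsubsection{Construction}

The \'etale sheafification of algebraic cobordism is built from syntomic cohomology. Syntomic cohomology is computed on a stack which contains the prismatization as an open substack, and open substacks extend uniquely to deformations. This suggests defining $\MU_\Pri$ as a localization. The difficulty is to recognize the complementary closed substack, the \emph{Hodge locus}, using only syntomic cohomology. We cut it out by means of a supersingular elliptic curve, and then descend from characteristic $p$.

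The de Rham comparison needs a different idea, as no map between its two sides is visible. We restrict cobordism to the Hodge locus and show that the resulting theory is a truncation of its own Goodwillie derivative. This makes it linear over the structure sheaf. We then use the loop space of $\Ga$ to prove that such linear theories are determined by their formal group laws.

\subsection{Other perspectives}

Loop spaces of formal groups were introduced by Moulinos, Robalo and To\"en \cite{MRT}. Their HKR spectral sequences are studied in \cite{Mun}, and their relation with elliptic loop spaces in \cite{SST,BK2}. The paper \cite{BK2} recovers Grojnowski's equivariant theory over $\bC$, and obtains the sheaf of topological modular forms from the value of the spectral theory on a point. Our comparison is complementary: it is non-equivariant, but it sees the torsion in the cohomology of an arbitrary smooth proper scheme.

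That prismatic cohomology should admit extraordinary coefficients is Lurie's conjectural \emph{prismatic stable homotopy theory}; see the accounts in \cite{BH,CF}. Following his ideas, Carmeli and Feng \cite{CF} construct syntomic spectra and an approximation to this theory over perfect fields. Syntomic cobordism, and the idea of deforming $F$-gauges by means of motives, come from that circle of ideas. We rely essentially on the Hopkins--Morel theorem at the characteristic, due to Bachmann and Hopkins \cite{BH}. Our use of derivatives is modelled on the theorem of Dundas and McCarthy \cite{DM}.

We do not construct the category that Lurie predicts. Nor do we prove that the equivalence in Theorem~\ref{thmB}(iii) is multiplicative.

\section{Loop spaces of formal groups}

\subsection{Recollections on derived geometry}

Rings are animated, and exterior and symmetric powers are derived. Degrees are homological. Spectra are $p$-complete, as are their colimits and tensor products, and $\RHom$ denotes a mapping spectrum. We tacitly bound the cardinality of our rings.

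A \emph{presheaf} is a functor from rings to spectra. Zariski sheaves are evaluated on schemes by descent. We put $F^Z=F(-\times Z)$, and $F^{BG}=\Tot F^{G^\bullet}$ for a flat affine group scheme $G$. If $F$ is graded by weight, then $F(c)_n=F_{n+c}$. On $\OC$-algebras we write
\[ H_j(A)=\textstyle\bigwedge^j\LL_{A/\OC}[j], \]
with $H_j=0$ for $j<0$.

We choose the generators $a_i$ in the usual way, so that $\MU_{(p)}/(p,a_i:i\neq p^h-1)$ is the connective Morava K-theory $k(h)$.

\subsection{The universal theory}

Let $\Gh$ be a formal group with a coordinate over a ring $R$, let $G$ be its Cartier dual, and put $S=BG$. Then
\[ D:=\OO(S)\simeq\RHom_{\OO(\Gh)}(R,R) \]
is free on $1$ and a class $\eta$ of degree $-1$. Hence $\Map(S,\bA^1)=\spc\Sym_R(D^\vee)$. Every $R$-algebra $A$ is a colimit of polynomial algebras, so $\Map(S,\spc A)$ is affine. Its ring of functions is $\HH^{\Gh}(A)$, and it commutes with colimits in $A$ and with base change.

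Loop rotation makes $\HH^{\Gh}(A)$ a module over $D^\vee=R[\varepsilon]/\varepsilon^2$, where $|\varepsilon|=1$. The Tate construction $\HP^{\Gh}$ is $\HH^{\Gh}((t))$ with the additional differential $t\varepsilon$, where $|t|=-2$. For $\Ga$ we have $\HH^{\Ga}(A)=\bigoplus_j\bigwedge^j\LL_{A/R}[j]$, and $\varepsilon$ is the de Rham differential \cite{MRT}.

Now take the universal formal group over $\OC\otimes\Laz$. Give its coordinate weight $1$ and $a_i$ weight $-i$. We obtain graded functors $\HH_n$ on $\OC$-algebras. The base point of $S$ makes $\HH_n(A)$ an $A$-module. The ideals $\Laz_{\geq c}$ define a filtration with
\[ \gr^c\HH_n=H_{n+c}\otimes\Laz_c. \]
The weight $n$ part of the Tate construction is $\HP_n=\prod_r\HH_{n+r}t^r$. On a quasi-compact smooth scheme, only finitely many values of $r$ and $c$ contribute to each homotopy group.

\begin{lemma}\label{tori}
Let $T$ be a split torus with character lattice $\Lambda$. Then $(\HH_n/\Fil^c)(BT)$ is discrete. It is naturally the weight $n$ part of the ring of functions on $\Gh_T:=\Hom(\Lambda,\Gh)$ over $\OC\otimes\Laz/\Laz_{\geq c}$. In particular $H_n(BT)=\Sym^n(\Lambda\otimes\OC)$.
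\end{lemma}

\begin{proof}
Cartier duality gives a homomorphism $\Gh_T\to\Map_*(S,BT)$. Looping it gives a map $T\times\Omega\Gh_T\to\Map(S,T)$, natural in $T$. For $T=\mathbf{G}_m$, the functions on either side form an exterior algebra over $\OO(T)$ on a class of degree $1$. The map matches these classes through $\operatorname{Lie}\Gh\simeq H^1(S,\OO)$, so it is an equivalence.

The cosimplicial module $\OO(T^\bullet)$ is homotopy equivalent to the base ring. The simplicial scheme $(\Omega\Gh_T)^\bullet$ is the \v{C}ech nerve of the origin of $\Gh_T$, so its functions totalize to $\OO(\Gh_T)$.
\end{proof}

\section{Syntomic cohomology and $F$-gauges}

\subsection{Recollections on $F$-gauges}

Our references are \cite{Bh,BL}. Let $A$ be an algebra over a perfectoid ring $P$, which for us is $k$ or $\OC$. The Rees algebra of the Nygaard filtration,
\[ \NN(A)=\textstyle\bigoplus_{n\in\bZ}\Fil^n_N\Pri_A, \]
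is an algebra over $\NN(P)=\Ainf(P)[u,t]/(ut-\xi)$. Here $u$ has weight $1$ and $t$ has weight $-1$, and $\xi=p$ if $P=k$. All modules are $(p,\xi)$-complete. We use the following facts.
\begin{itemize}
\item The functor $\NN$ preserves colimits of $P$-algebras. Its localizations at $t$ and at $u$ both have weight zero part $\Pri_A$, the second through the Frobenius.
\item $\NN(A)/u=\bigoplus\Fil^n\dR_{A/P}$ and $\NN(A)/(u,t)=\bigoplus\bigwedge^n\LL_{A/P}[-n]$.
\item For any ring $A$, the functors $\Pri\{n\}$ and $\Fil^m_N\Pri\{n\}$ satisfy descent along the \v{C}ech nerve $A\to A\otimes\bF_p^{\otimes\bullet+1}$ \cite[\S\S 4.4, 5.5]{BL}. We call this \emph{derived descent}.
\end{itemize}

An \emph{$F$-gauge} over $A$ is a graded $\NN(A)$-module together with an identification of the two $\Pri_A$-modules obtained by localizing it. The category $\FG(A)$ of these does not depend on $P$. It is the category of $\NN(A)$-modules in $\FG(P)$. We write $\OO$ for its unit and $R\Gamma=\RHom(\OO,-)$, so that $R\Gamma(\OO\{n\})=\bZ_p(n)(A)$.

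Let $j_*\OO$ be the $F$-gauge with underlying module $\NN[1/t]\oplus\NN[1/u]$. It satisfies $R\Gamma(j_*\OO\{n\})=\Pri_A\{n\}$. Put
\[ \Gamma=\fib(\OO\to j_*\OO),\qquad\delta=\NN(P)/(u,t). \]
Both localizations of $\Gamma$ and $\delta$ vanish. Thus $\RHom(\Gamma,j_*\OO\{n\})=0$. Moreover, maps into an $F$-gauge whose localizations vanish are simply maps of graded modules.

On $W$-algebras, consider the graded sheaves of $E_\infty$-rings
\[ \ZZ_n=\bZ_p(n)[2n],\qquad\PP_n=\Pri\{n\}[2n], \]
and let $\II=\fib(\ZZ\to\PP)$. An object $M$ of $\FG(A)$ defines a graded $\ZZ$-module $\ZZ_M$ on $A$-algebras, by
\[ (\ZZ_M)_n(A')=R\Gamma\big(M\otimes_{\NN(A)}\NN(A')\{n\}\big)[2n]. \]
We have $\ZZ_{M\{c\}}=\ZZ_M(c)[-2c]$, $\ZZ_{j_*\OO}=\PP$ and $\ZZ_\Gamma=\II$. Over $\OC$ we have $(\ZZ_\delta)_n=H_n$.

\subsection{Supersingular generation}

Fix a supersingular elliptic curve $E$ over $k$.

\begin{lemma}\label{generate}
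The category $\FG(k)$ is generated under colimits and shifts by the objects $\NN(E)^{\otimes r}\{n\}$.
\end{lemma}

\begin{proof}
The unit and the Chern class of the origin give a map $\OO\oplus\OO\{-1\}[-2]\to\NN(E)$. Write its cone as $h[-1]$. Reducing modulo $(u,t)$ shows that $h$ is free on generators $e_0,e_1$ of weights $0,1$. The cup product identifies $h^\vee$ with $h\{1\}$.

The ring $\End(E)\otimes\bZ_p=\bZ_{p^2}\oplus\bZ_{p^2}\Pi$ acts on $h$, where $\Pi^2=p$ and $\Pi a=\bar{a}\Pi$. The idempotents of $\bZ_{p^2}\otimes W$ split the module $h$ into two lines, and $\Pi$ exchanges them. So we may choose the $e_i$ on these lines, with
\[ \Pi e_0=te_1,\qquad\Pi e_1=ue_0. \]
It follows that the action map $\OO^{\oplus4}\to h^\vee\otimes h$ is injective. Its image consists of the matrices whose two off-diagonal entries are divisible by $t$ and by $u$ respectively. Its cokernel is therefore
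\[ N=k[u]x\oplus k[t]y, \]
with $x$ and $y$ of weights $1$ and $-1$. The ideal $(u,t)\subset\OO/p$ has the same underlying module, and after rescaling $y$ it has the same Frobenius. We obtain an exact sequence $0\to N\to\OO/p\to\delta\to0$. Thus $\delta$ lies in the thick subcategory generated by our objects.

Suppose that $M$ is right orthogonal to all our objects. Then it is orthogonal to all twists of $\delta$, so $M/(u,t)=0$ and $M\simeq M\otimes j_*\OO$. In that case $R\Gamma(M)$ is the common localization of $M$. As it vanishes, $M=0$.
\end{proof}

\subsection{Full faithfulness}

\begin{proposition}\label{ff}
For any $k$-algebra $A$, the functor $M\mapsto\ZZ_M$ is fully faithful on $\FG(A)$.
\end{proposition}

\begin{proof}
Consider $\RHom(M,M')\to\RHom_\ZZ(\ZZ_M,\ZZ_{M'})$. Both sides turn colimits in $M$ into limits, so we may assume that $M$ is a base change from $\FG(k)$. Restriction of presheaves to $A$-algebras has the right adjoint $F\mapsto F(-\otimes_kA)$, so we may assume that $A=k$. By Lemma~\ref{generate} we may take $M=\NN(E)^{\otimes r}\{n\}$. The case $r=0$ is a tautology, and we proceed by induction using duality.

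Choose $\gamma\in\End(E)$ whose characteristic polynomial $f$ is irreducible modulo $p$. Then $f(\gamma^*)$ kills $h$ and is invertible on the other two pieces of $\NN(E)$. Hence, for $F$ of the form $\ZZ_{M'}$, the unit and the Chern class of the origin induce an equivalence
\[ F\oplus F(-1)\simeq F^E[f(\gamma^*)^{-1}]. \]
This gives a trace $F^E\to F(-1)$, natural for \emph{all} $\ZZ$-linear maps between such $F$.

Define $F\to F^{E\times E}(1)$ as multiplication by the Chern class of the diagonal. Define $F^{E\times E}(1)\to F$ by restricting to the diagonal and taking the trace. The two zigzag composites are induced by endomorphisms of $\NN(E)$. These are invertible, because they are so modulo $(u,t)$ by Serre duality.

Thus $F\mapsto F^E$ is left adjoint to $F\mapsto F^E(1)$ on the full subcategory spanned by the $\ZZ_{M'}$. The same unit exhibits $-\otimes\NN(E)$ as left adjoint to $-\otimes\NN(E)\{1\}[2]$ on $\FG(k)$. Since $\ZZ_{M\otimes\NN(E)}=\ZZ_M^E$, the claim for $M\otimes\NN(E)$ follows from the claim for $M$.
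\end{proof}

Call $M'\in\FG(\OC)$ \emph{admissible} if it lies in the thick subcategory generated by the twists of $\Gamma$ and $\Gamma\otimes\NN(\bA^1)$.

\begin{corollary}\label{epi}
\begin{enumerate}
\item On $W$-algebras, the internal hom $\iHom_\ZZ(\II,\PP)$ vanishes.
\item For $M,M'\in\FG(\OC)$ with $M'$ admissible, we have $\RHom(M,M')\simeq\RHom_\ZZ(\ZZ_M,\ZZ_{M'})$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) The value of the internal hom at $A$ is computed on $A$-algebras. By derived descent for $\PP$, it is the totalization of its values at the rings $A\otimes\bF_p^{\otimes\bullet+1}$. These are $k$-algebras, over which the value in weight $n$ is $\RHom(\Gamma,j_*\OO\{n\})[2n]=0$ by Proposition~\ref{ff}.

(ii) The weight $n$ part of $\Gamma\otimes\NN(A)$ is the fibre of $\Fil_N^n\Pri_A\to\Pri_A\oplus\Pri_A$. Hence the graded module $M'\otimes\NN(A)$ satisfies derived descent in $A$, and so does $\ZZ_{M'}$. Both sides of the claim are therefore totalizations of their analogues over $\OC\otimes\bF_p^{\otimes\bullet+1}$, where Proposition~\ref{ff} applies.
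\end{proof}

\section{Prismatic cobordism}

\subsection{Syntomic cobordism}

\begin{proposition}\label{syn}
On $W$-algebras there is a graded Zariski sheaf of $E_\infty$-rings $\RR$, with a complete multiplicative filtration, such that:
\begin{enumerate}
\item on smooth $W$-schemes $\RR$ receives a filtered ring map from $\bigoplus_n\Sigma^{2n,n}\MGL$ with its slice filtration;
\item $\gr^0\RR\simeq\ZZ$, and the monomials in the $a_i$ induce equivalences $\ZZ(c)\otimes\Laz_c\simeq\gr^c\RR$ for $c\geq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The sum $\bigoplus_n\Sigma^{2n,n}\MGL$ is a graded $E_\infty$-ring \cite[\S 16]{BHo}. Bachmann and Hopkins prove that $\MGL/(a_1,a_2,\ldots)\simeq H\bZ$ over any base \cite{BH}. Consequently the slices of $\MGL$ over $W$ are $\Sigma^{2c,c}H\bZ\otimes\Laz_c$ after localizing at $p$, by \cite{Sp} and \cite[Thm.~B.4]{BHo}.

Take a finite stage of the slice tower. Sheafify it in the \'etale topology, complete at $p$, and evaluate on the $p$-henselization $A^h$ of a smooth $W$-algebra $A$. This defines $(\RR/\Fil^c)(A)$.

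Let $j$ be the inclusion of the generic fibre. Modulo $p^\nu$, both \'etale motivic and syntomic cohomology of weight $n$ are obtained from $\tau^{\leq n}Rj_*\mu_{p^\nu}^{\otimes n}$ by restricting the top cohomology sheaf to the symbols of units \cite{Ge,Sa,BM}. This truncation is compatible with products. It therefore identifies $\gr^0\RR$ with $\ZZ$ as a graded $E_\infty$-ring.

Finally, $\bZ_p(n)$ preserves sifted colimits \cite[Thm.~5.1]{AMMN}. We may thus extend $\RR/\Fil^c$ from polynomial algebras to all $W$-algebras by sifted colimits, without changing its layers or its values on smooth algebras. Take the limit over $c$.
\end{proof}

\subsection{The definition}

Let $\MM$ be the category of graded, completely filtered $\RR$-modules in presheaves. A $\ZZ$-module placed in a single filtration degree defines an object of $\MM$.

\begin{theorem}\label{localize}
There is an $E_\infty$-algebra $\RR_\Pri$ in $\MM$ with $\gr\RR_\Pri\simeq\gr\RR\otimes_\ZZ\PP$.
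\end{theorem}

\begin{proof}
Let $\mathrm{Loc}$ be the localization of $\MM$ which kills the localizing tensor ideal generated by $\II$. It is compatible with the tensor product, and $F$ is local if and only if $\iHom(\II,F)=0$.

This internal hom is complete, with associated graded $\iHom_{\gr\RR}(\II,\gr F)$. Now $\gr\RR$ is a $\ZZ$-algebra, so the bar resolution expresses the latter as a totalization of the objects
\[ \iHom_\ZZ\big(\II\otimes_\ZZ(\gr\RR)^{\otimes_\ZZ q},\gr F\big). \]
By Corollary~\ref{epi}(i), every twist of $\PP$, in any filtration degree, is local. It follows that $\mathrm{Loc}$ sends the layer $\ZZ(c)\otimes\Laz_c$ to $\PP(c)\otimes\Laz_c$. The $\RR/\Fil^c$ form a tower of $E_\infty$-algebras in $\MM$, and we put $\RR_\Pri=\lim_c\mathrm{Loc}(\RR/\Fil^c)$.
\end{proof}

\begin{definition}
\emph{Prismatic cobordism} $\MU_\Pri$ is the weight zero part of $\RR_\Pri$.
\end{definition}

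It is a Zariski sheaf because its layers are. This proves Theorem~\ref{thmA}.

To divide an object of $\MM$ by a set of generators, we tensor it with the corresponding modules $\RR/a_i$, where $a_i$ has filtration $i$. This replaces $\Laz$ by its quotient in all layers. We write the proofs of Theorem~\ref{thmB}(ii) and (iii) for the undivided theory. For a quotient, one tensors each $\RR$-module and each $\RR$-linear map below in this way, and the arguments are unchanged.

\subsection{The \'etale comparison}

Let $X$ be smooth and proper over $\OC$, of relative dimension $d$. The complex $\Pri_X$ is perfect over $\Ainf$ \cite{BMS1,BMS2}, so only finitely many layers contribute to each homotopy group of $\RR_\Pri(X)$.

\subsubsection{Proof of Theorem~\ref{thmB}(i)}

A generator $e$ of $\Ainf\{1\}$ gives a unit of $\RR_\Pri(\OC)$ of weight $1$ and degree $2$. The classes $a_ie^i$ are polynomial generators of $\pi_*\MU_\Pri(\OC)$ over $\Ainf$. Dividing $\MU_\Pri(X)$ by all of them leaves $\Pri_X$, as we see on layers. A bounded below module over a connective ring is perfect once its base change to $\pi_0$ is. \qed

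\subsubsection{Proof of Theorem~\ref{thmB}(ii)}

Fix $n>d+1$. Define $\RR^\eta$ like $\RR$, but by evaluating the \'etale sheaves on $A^h[1/p]$. This makes sense for $A$ smooth over $\OC$, as the latter ring is ind-smooth over $K$. Kan extension from polynomial algebras gives a map $\RR\to\RR^\eta$. At each finite stage of the slice tower we obtain maps of $p$-complete spectra
\[ \RR_n(X)\longrightarrow\RR^\eta_n(X)\longleftarrow(\Sigma^{2n,n}\MGL)(X_C)\longrightarrow\MU^{X(\bC)}[2n], \]
the last being Betti realization.

On layers these are the comparison maps between syntomic, \'etale, motivic and singular cohomology, in weights greater than $d+1$. They are equivalences by \cite[Thm.~1.8]{BM}, proper base change, and the Bloch--Kato conjecture. Hence $\pi_i\RR_n(X)=\MU^{2n-i}(X(\bC))\otimes\bZ_p$.

Next we claim that
\[ \bZ_p(n)(X)\otimes_{\bZ_p}W(C^\flat)\longrightarrow\Pri_X\{n\}[1/\mu]^\wedge_p \]
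is an equivalence. This may be checked modulo $p$. The class $\beta\in H^0(\bZ_p(1)(\OC))$ defined by $\epsilon$ maps to $\mu$ times a generator of $\Ainf\{1\}$. Multiplication by $\beta$ is invertible on $\bF_p(n)(X)$ in our range of weights. So $\bF_p(n)(X)$ is the colimit along $\beta$, which is the fibre of $\varphi-1$ on $(\Pri_X/p)[1/\mu]$. The cohomology groups of the latter are finite-dimensional \'etale $\varphi$-modules over the algebraically closed field $C^\flat$. On such a module $\varphi-1$ is surjective and the invariants give a basis. This proves the claim.

Applying the claim to each layer and using the five lemma, we find
\[ \pi_*\RR_n(X)\otimes_{\bZ_p}W(C^\flat)\simeq\pi_*\big((\RR_\Pri)_n(X)[1/\mu]^\wedge_p\big). \]
Dividing by the unit $\beta^n$ finishes the proof. \qed

\section{Rigidity of Hodge cohomology}

In this section functors are defined on finitely generated polynomial $\OC$-algebras, and extended to all $\OC$-algebras by sifted colimits. We write $\OO$ for $H_0$. A functor is \emph{$\OO$-linear} if it is a module over $\OO$. We write $\RHom_\OO$ for linear maps and $\RHom$ for arbitrary ones.

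\subsection{Loops as test objects}

Here $G$, $S$ and $D$ refer to $\Ga$, and $LA=\bigoplus_jH_j(A)$ is the ring of functions on its loop space. Thus $\OO(G)$ is the divided power algebra, with basis $\gamma_0,\gamma_1,\ldots$. Scaling gives $\gamma_a$ weight $a$ and $\eta$ weight $1$.

Let $\ell$ be the co-Lie complex of $G$. It is connective, and $\pi_0\ell$ is spanned by the $d\gamma_a$. It is defined over $\bZ$ and perfect in each weight, and $G$ is rationally $\mathbf{G}_a$. Hence $\Sym^n\ell$ vanishes in weights less than $n$, equals $\OC$ in weight $n$, and is killed by a power of $p$ in each higher weight.

For an $\OO$-linear functor $F$ we put $\widetilde{F}=F^S\otimes_D\OC$, using the base point of $S$. This is again $\OO$-linear.

\begin{lemma}\label{tilde}
There are natural equivalences
\[ H_n^S\simeq\bigoplus_aH_a\otimes D\otimes\Sym^{n-a}\ell,\qquad\widetilde{H}_n\simeq\bigoplus_aH_a\otimes\Sym^{n-a}\ell, \]
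and the totalization defining $H_n^S$ commutes with tensoring by any complex.
\end{lemma}

\begin{proof}
The cotangent complex of the simplicial group $G^\bullet$ is the tensor product of $\OO(G^\bullet)$ with the cosimplicial model of $\ell[-1]$. By d\'ecalage, its $b$-th exterior power totalizes to $D\otimes\Sym^b(\ell)[-b]$. Both tensor factors are homotopy equivalent to cosimplicial objects with a finite skeleton, so totalization commutes with tensor products. Now apply the K\"unneth formula.
\end{proof}

Let $\lambda_j:\widetilde{H}_j\to\OO$ be the projection to the weight $j$ part of $\OO\otimes\Sym^j\ell$. We use the same name for its composite with $H_j^S\to\widetilde{H}_j$. Say that $F$ is of \emph{Hodge type} if its underlying functor of spectra is a finite sum $\bigoplus H_a\otimes V_a$, with $V_a$ complexes of $\OC$-modules. By Lemma~\ref{tilde}, $F^S$ then preserves sifted colimits.

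\begin{lemma}\label{retract}
Let $F$ be of Hodge type. A homotopy class of maps $f:F\to H_j[d]$ is determined by $\lambda_j\circ f^S$. If $F$ is $\OO$-linear, a homotopy class of linear maps $f$ is determined by $\lambda_j\circ\widetilde{f}$. The same holds for maps to $H_j/p^\nu$.
\end{lemma}

\begin{proof}
Evaluation of loops gives a map $F(A)\to F^S(LA)$, natural in $F$. For linear $F$, the further composite to $\widetilde{F}(LA)$ is $A$-linear. A map from $F^S$ or $\widetilde{F}$ to $\OO[d]$ thus yields a map $F(A)\to LA[d]$, which we may project to $H_j(A)[d]$.

By naturality, this construction takes $\lambda_j\circ f^S$, or $\lambda_j\circ\widetilde{f}$, to $\theta_j\circ f$. Here $\theta_j$ is the endomorphism of $H_j$ obtained in the same way from $\lambda_j$. The $\theta_j$ form a linear ring endomorphism of $\bigoplus H_j$, so it is enough to see that $\theta_1$ is invertible.

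For $A=\OC[s]$, evaluation pulls $s$ back to $s+ds\cdot\eta$. The derivative of $\eta:S\to B\mathbf{G}_a$ at the base point is $d\gamma_1$. Hence $\theta_1(ds)=\pm ds$.
\end{proof}

\begin{proposition}\label{vanish}
\begin{enumerate}
\item $\pi_d\RHom(H_n,H_j)=0$ for $d\geq2$, and also for $d=1$ unless $j=n+1$.
\item $\pi_d\RHom_\OO(H_n,H_j)=0$ for $d\geq1$.
\item Let $F$ be $\OO$-linear of Hodge type, with all $V_a$ $3$-connective. Then $\pi_d\RHom_\OO(F,H_j)=0$ for $d\geq-1$.
\item $\Ext^1_\OO(H_n,H_j)$ is $p$-power torsion, and vanishes for $j\leq n$.
\item A linear map from $H_n$ to $H_j$ or $H_j/p^\nu$ vanishes if it kills the class $x_1\cdots x_n\in H_n(B\mathbf{G}_m^n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Lemma~\ref{retract} throughout. Note that $\lambda_j\circ f^S$ and $\lambda_j\circ\widetilde{f}$ have weight $j$ for the scaling action of $\OC^\times$ on $G$.

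(i) The functor $H_n^S$ is $(-1)$-connective and $\OO$ is discrete. This gives the claim for $d\geq2$. For $d=1$ we must consider natural additive maps
\[ \pi_{-1}H_n^S=\OO\eta\otimes\pi_0\Sym^n\ell\longrightarrow\OO. \]
The target is torsion-free, so such a map is determined by its restriction to weight $n+1$. Scaling by integers prime to $p$ shows that it vanishes unless $j=n+1$.

(ii) The functor $\widetilde{H}_n$ is connective.

(iii) The functor $F^S$ is $2$-connective. The bar construction filters $\widetilde{F}$ with layers $F^S$, because the augmentation ideal of $D$ is $\OC[-1]$. So $\widetilde{F}$ is $2$-connective.

(iv) Consider $\Ext^1_\OO(\widetilde{H}_n,\OO)$. The summands of $\widetilde{H}_n$ with $a\geq2$ contribute nothing, by connectivity. Neither does the summand with $a=1$, since a natural linear map $\Omega^1\to\OO$ sends $ds$ to a function of $s$ vanishing at all constants. There remains $\Ext^1_{\OC}(\Sym^n\ell,\OC)$. Since $k$ is infinite, the elements of weight $j$ in this group are those of its $j$-th graded factor. That factor has the stated properties.

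(v) The map $\lambda_j\circ\widetilde{f}$ is given by a functional on $\Sym^n\pi_0\ell$. Over $B=\OC[y_1,\ldots,y_n]/(y_1^N,\ldots,y_n^N)$, the characters $\sum_ay_i^a\gamma_a$ of $G$ define a map $S_B\to B\mathbf{G}_m^n$. It pulls $x_1\cdots x_n$ back to
\[ \prod_i\Big(\sum_{a\geq1}y_i^a\,d\gamma_a\Big)\in\pi_0\widetilde{H}_n(B). \]
If $f$ kills $x_1\cdots x_n$, then the functional kills all coefficients of this product. As $N$ varies, these span $\Sym^n\pi_0\ell$.
\end{proof}

\subsection{Pure functors}

An $\OO$-linear functor is \emph{pure} if it is a finite extension of copies of the $H_j$. By Proposition~\ref{vanish}(ii), pure functors form an ordinary category. By Lemma~\ref{tori}, a pure functor $F$ defines a functor from lattices to discrete $\OC$-modules,
\[ \rho(F):\Lambda\longmapsto F(BT). \]
Extensions go to short exact sequences, and $\rho(H_n)=\Sym^n$.

\begin{theorem}\label{rigid}
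The functor $\rho$ is fully faithful on pure functors.
\end{theorem}

\begin{proof}
By the five lemma it suffices to show that $\rho$ is bijective on $\Hom(H_n,H_j)$ and injective on $\Ext^1(H_n,H_j)$.

A natural map $\Sym^n\to\Sym^j$ is determined by the image of $x_1\cdots x_n$. This is a polynomial which is additive in each variable, and hence multilinear. So the map is zero for $j\neq n$ and a scalar for $j=n$. Together with Proposition~\ref{vanish}(v), this proves the first assertion.

For the second we may assume $j>n$. By Proposition~\ref{vanish}(iv), any extension class is the Bockstein of some $f:H_n\to H_j/p^\nu$. If the extension splits on lattices, then $\rho(f)$ lifts to a map $\Sym^n\to\Sym^j$, which is zero. So $f=0$ by Proposition~\ref{vanish}(v).
\end{proof}

\subsection{Derivatives}

Let $F$ be any functor, and $V$ a connective $A$-module. Write $\overline{F}(A\oplus V)$ for the fibre of $F(A\oplus V)\to F(A)$, where $A\oplus V$ is the trivial square-zero extension. The functor
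\[ V\longmapsto\operatorname{colim}_i\overline{F}(A\oplus V[i])[-i] \]
preserves colimits. It is therefore given by tensoring with an $A$-module $\partial F(A)$, naturally in $A$. Thus $\partial F$ is $\OO$-linear even if $F$ is not.

\begin{lemma}\label{jets}
There is a linear decomposition
\[ \partial H_n\simeq H_n\oplus H_{n-1}[1]\oplus K_n, \]
with $K_n$ as in Proposition~\ref{vanish}(iii). If $\varsigma$ denotes the generator of $V=A$, the inclusion of the first summand is $\omega\mapsto\omega\varsigma$.
\end{lemma}

\begin{proof}
Grade $A\oplus V$ by placing $V$ in weight $1$. For $V$ free, the weight one part of $H_n(A\oplus V)$ agrees with that of $H_n(\Sym_AV)$. Up to the shift by $n$, it is an extension of $\Omega_A^{n-1}\otimes V$ by $\Omega_A^n\otimes V$. The map $\omega\otimes v\mapsto d(v\omega)$ splits this extension naturally in $(A,V)$. This gives the first two summands.

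Let $K_n$ be the contribution of the higher weights. By the K\"unneth formula its underlying functor is $\bigoplus_aH_{n-a}\otimes V_a$. Here $V_a$ is the colimit over $i$ of the part of weight at least $2$ in $H_a(B)[-i]$, for $B=\OC\oplus U$ and $U=\OC[i]$.

For $i\geq2$ and $w\geq1$, the complex $\Sym^wU$ is $(i+2w-2)$-connective. So the cofibre of $\Sym U\to B$ is $(i+3)$-connective, and therefore so is $\LL_{B/\Sym U}$. The transitivity sequence shows that $H_a(B)$ differs from $B\otimes\Sym^a(U[1])$ by $(i+4)$-connective terms. The part of $B\otimes\Sym^a(U[1])$ of weight at least $2$ is $(i+3)$-connective. Hence $V_a$ is $3$-connective.
\end{proof}

\section{The de Rham comparison}

From now on $\MM$ and $\FG$ are formed over $\OC$.

\subsection{Lifts of $F$-gauges}

A \emph{lift} of an $F$-gauge $M$ is an object $P\in\MM$ with $\gr P\simeq\gr\RR\otimes_\ZZ\ZZ_M$. Then $P\{c\}:=P(c)[-2c]$ lifts $M\{c\}$, and the cone of a lifted map lifts the cone. For example, $\RR_\Pri$ lifts $j_*\OO$, and $\Gamma_\RR:=\fib(\RR\to\RR_\Pri)$ lifts $\Gamma$.

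\begin{lemma}\label{lift}
Let $P$ and $P'$ be lifts of $M$ and $M'$, with $M'$ admissible. Then $\RHom_\MM(P,P')$ has a complete filtration with layers
\[ \RHom(M,M'\{c\})[2c]\otimes\Laz_c,\qquad c\geq0. \]
\end{lemma}

\begin{proof}
The $c$-th layer is $\RHom_\ZZ(\ZZ_M,\gr^cP')$. Apply Corollary~\ref{epi}(ii).
\end{proof}

In particular, suppose that $\Ext^i(M,M'\{c\})=0$ for all $i\geq2$ and $c\geq1$. Then every map $M\to M'$ lifts, uniquely up to homotopy.

Let $\Theta=(\Gamma/u)[1]$, that is,
\[ \Theta=\OC[t^{\pm1}]/\OC[t],\qquad(\ZZ_\Theta)_n=(\dR/\Fil^n)[2n]. \]
There is a fibre sequence $\delta\to\Theta\{1\}\xrightarrow{t}\Theta$. So $\Theta$, $\delta$ and $\delta\otimes\NN(\bA^1)$ are admissible. We need the following $\Ext$ groups, all computed in graded modules over $\NN=\NN(\OC)$.
\begin{itemize}
\item Completeness gives $\RHom(j_*\OO,\NN)=0$. So the graded endomorphisms of $\Gamma$ are $\NN$, in degree zero.
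\item It follows that $\RHom(\Theta,\Theta\{c\})$ and $\RHom(j_*\OO/\xi,\Theta\{c\})$ have only $\Ext^0$ and $\Ext^1$.
\item By the Koszul resolution, $\Ext^i(\delta,\delta\{c\})$ is free of rank one over $\OC$ for $(i,c)=(0,0)$, $(1,\pm1)$ or $(2,0)$. It vanishes otherwise.
\end{itemize}

We may therefore lift $u$ to $\Gamma_\RR$, and its cone gives a lift $P$ of $\Theta$. We may then lift $t$ to a map $P\{1\}\to P$. Its fibre $Q$ is a lift of $\delta$, so
\[ \gr^cQ_n=H_{n+c}\otimes\Laz_c. \]
Any two lifts of $\delta$ are isomorphic. Each element of $\OC$ acts on $P$ and on $Q$ through its unique lift.

\subsection{Loop spaces as the Hodge locus}

\begin{theorem}\label{hodge}
There are equivalences $Q_n/\Fil^c\simeq\HH_n/\Fil^c$, compatible in $c$. They commute up to homotopy with the action of each element of $\OC$.
\end{theorem}

\subsubsection{Multiplication by a function}

Let $s$ be the coordinate on $\bA^1$.

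\begin{lemma}\label{coordinate}
Multiplication by $s$ lifts to a map $m_s:Q\to Q^{\bA^1}$, uniquely up to homotopy.
\end{lemma}

\begin{proof}
We have
\[ \delta\otimes\NN(\bA^1)=\big(\delta\otimes\OC\langle s\rangle\big)\oplus\big(\delta\{-1\}[-1]\otimes\OC\langle s\rangle ds\big). \]
By the list above, the layers with $c\geq1$ in Lemma~\ref{lift} have no $\pi_0$. Only the layer $c=1$ has a $\pi_{-1}$. So a lift is unique if it exists, and there is a single obstruction, lying in
\[ \Ext^2(\delta,\delta)\otimes\OC\langle s\rangle ds\otimes\Laz_1. \]

The group $\operatorname{Gal}(C/K)$ acts on $\MM$, because $\RR$ is defined over $W$. The obstruction does not depend on the choice of the lift $Q$, so it is Galois invariant. In the group above, $ds$ is invariant: the identification of $(\ZZ_\delta)_1$ with $H_1$ carries syntomic Chern classes to $d\log$, and so involves no twist.

On the other hand, $\Ext^2(\delta,\delta)$ is dual to the determinant of the conormal module of $(u,t)$, which is $\xi\Ainf/\xi^2\Ainf$. It is thus a lattice in $C(-1)$. By Tate's theorem \cite{Ta}, $C(-1)$ has no nonzero invariants. The obstruction vanishes.
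\end{proof}

\subsubsection{Proof of Theorem~\ref{hodge}}

Fix $c$, and let $U_n=\partial(Q_n/\Fil^c)$. This is an $\OO$-linear functor with a finite filtration, whose layers are $\partial H_{n+a}\otimes\Laz_a$ for $a<c$. The graded functor $U$ is also an $\RR$-module, and the action of $\RR$ commutes with the linear structure.

We first evaluate $U$ on tori. By Lemma~\ref{jets}, the only homotopy of the spectra $\partial H_n(\OC)$ in degrees at most $2$ is generated by
\[ \varsigma\in\pi_0\partial H_0(\OC)\qquad\text{and}\qquad d\varsigma\in\pi_1\partial H_1(\OC). \]
These classes lift to $U_0(\OC)$ and $U_1(\OC)$, since the higher layers have no homotopy in the degree below.

Let $x_1,\ldots,x_r\in\pi_0\RR_1(BT)$ be the Chern classes of a basis of $\Lambda$. The groups $\pi_0$ and $\pi_1$ of each layer of $U_n(BT)$ are free on the products of $\varsigma$, respectively $d\varsigma$, with monomials in the $a_i$ and $x_i$. All these products lift to the corresponding step of the filtration. Consequently
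\begin{equation}\label{onTori}
\textstyle\bigoplus_n\pi_0U_n(BT)\simeq(\OC\otimes\Laz/\Laz_{\geq c})[x_1,\ldots,x_r]\cdot\varsigma.
\end{equation}
Its dependence on $\Lambda$ is given by the formal group law of $\MGL$, which is the universal one.

Next we truncate $U$. Give $\OO$-linear functors the $t$-structure whose connective part is generated under colimits and extensions by the $H_n$ and the $K_n[-2]$. Write $\varpi_i$ for its homotopy objects. By Proposition~\ref{vanish}(ii) and (iii), pure functors lie in the heart. Thus $\varpi_0\partial H_n=H_n$ and $\varpi_1\partial H_n=H_{n-1}$.

We claim that $\varpi_0\Fil^aU_n$ is pure, with layers $H_{n+b}\otimes\Laz_b$ for $a\leq b<c$, and that its value on $BT$ is $\pi_0\Fil^aU_n(BT)$. We use descending induction on $a$. It suffices to show that the boundary map
\[ H_{n+a-1}\otimes\Laz_a=\varpi_1\gr^aU_n\longrightarrow\varpi_0\Fil^{a+1}U_n \]
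vanishes. It is a map between pure functors. It vanishes on tori, since all classes in $\pi_1\gr^aU_n(BT)$ lift. So it is zero by Theorem~\ref{rigid}.

Comparing \eqref{onTori} with Lemma~\ref{tori}, we get $\rho(\varpi_0U_n)\simeq\rho(\HH_n/\Fil^c)$, compatibly with the filtrations and with change of $c$. Theorem~\ref{rigid} now gives compatible equivalences $\varpi_0U_n\simeq\HH_n/\Fil^c$.

Finally, working modulo $\Fil^c$, consider the composite
\[ Q_n(A)\xrightarrow{m_s}Q_n(A[s])\longrightarrow\overline{Q}_n(A\oplus A\varsigma)\longrightarrow U_n(A)\longrightarrow(\varpi_0U_n)(A), \]
where the second map sends $s$ to $\varsigma$. By Lemma~\ref{jets} it is the identity on each layer, so it is an equivalence.

For $b\in\OC$, uniqueness in Lemma~\ref{coordinate} shows that $m_s\circ b$ is homotopic to $m_s$ followed by the substitution $s\mapsto bs$. That substitution induces the action of $b$ on $U_n$. This proves the last assertion. \qed

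\subsection{Loop rotation}

We now prove Theorem~\ref{thmB}(iii). We work modulo $\Fil^c$ until further notice.

\subsubsection{Two towers}

Consider the towers, indexed by $r\in\bZ$,
\[ Y^r=P_r[-2r],\qquad Y'^r=\HP_0\Big/\prod_{r'\geq r}\HH_{r'}t^{r'}. \]
Both vanish for $r\ll0$. Their layers are $Q_r[-2r]$ and $\HH_r[-2r]$, which are identified by Theorem~\ref{hodge}.

The connecting maps of the two towers are filtered maps $\HH_r[1]\to\HH_{r+1}$. On $\gr^a$ each is the de Rham differential tensored with $\Laz_a$. For $Y$ this is the connecting map of the Hodge filtration, and for $Y'$ it is loop rotation for $\Ga$.\footnote{The two conventions may differ by an overall sign, which we absorb into $t$.} Their difference therefore raises the filtration. Such maps are built from the groups
\[ \pi_1\RHom(H_{r+a},H_{r+1+b}),\qquad b>a, \]
which vanish by Proposition~\ref{vanish}(i). So the connecting maps agree.

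The spectrum of maps of towers $Y\to Y'$ has a complete filtration with layers
\[ \prod_r\RHom(Q_r,\HH_{r+i})[-2i],\qquad i\geq0. \]
By Proposition~\ref{vanish}(i), the $i$-th layer has homotopy only in degrees at most $1-2i$. Hence the space of maps of towers is a union of components of the space of maps between their layers. The only obstruction, which occurs for $i=1$, is the failure to commute with the connecting maps.

We conclude that the equivalences of Theorem~\ref{hodge} extend uniquely to an equivalence $Y\simeq Y'$. By uniqueness, it is compatible with change of $c$ and with the action of each element of $\OC$.

\subsubsection{Proof of Theorem~\ref{thmB}(iii)}

Projection to the summand $\OC[t^{\pm1}]$ defines compatible maps of $F$-gauges $j_*\OO/\xi\to\Theta\{r\}$. In weight $n$ they induce the projection $\dR\to\dR/\Fil^{n+r}$.

By Lemma~\ref{lift}, they lift uniquely to maps $\RR_\Pri/\xi\to P\{r\}$. By uniqueness, the lifts are compatible with change of $r$, and commute up to homotopy with each element of $\Ainf$. In weight zero we obtain a natural transformation
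\[ \MU_\Pri/\xi\longrightarrow\lim_{r,c}Y^r\simeq\lim_{r,c}Y'^r. \]

Let $X$ be smooth of relative dimension $d$, and take $r>d$. Then $\MU_\Pri(X)/\xi\to Y^r(X)$ is an equivalence on each layer, since $\Fil^r\dR_{X/\OC}=0$. Likewise $Y'^r(X)=\HP_0(X)$, since $\HH_{r'}(X)=0$ for $r'>d$. Passing to the limit over $c$ finishes the proof. \qed

\subsection{Example: Morava K-theory}

Put $m=p^h-1$. We divide all theories by $p$ and by the $a_i$ with $i\neq m$. Write $k(h)_\Pri$ for the resulting quotient of $\MU_\Pri$, and $\HP_0^h$ for that of $\HP_0$. The base change of $\HP_0^h(X)$ from $\OC/p$ to $k$ is the corresponding theory $\HP_0^h(X_k)$ of the special fibre.

\begin{theorem}\label{degreewise}
For $X$ smooth and proper over $\OC$, and every $i\in\bZ$,
\[ \dim_{\bF_p}k(h)^{-i}(X(\bC))\leq\dim_k\pi_i\HP_0^h(X_k). \]
\end{theorem}

\begin{proof}
Write $r$ and $b$ for the two sides. The module $N=\pi_ik(h)_\Pri(X)$ is killed by $p$, because the ring $\MU_\Pri(\OC)$ is even and $p$-torsion-free. It is computed from finitely many copies of the perfect complex $\Pri_X/p$, so it is finitely presented over the valuation ring $\OC^\flat$.

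By Theorem~\ref{thmB}(ii), $N$ has rank $r$. Thus $N/\xi$ contains $(\OC/p)^r$. By Theorem~\ref{thmB}(iii), $N/\xi$ embeds in $\pi_i\HP_0^h(X)$.

The latter is a homotopy group of a perfect complex over $\OC/p$, namely $\HP_0^h(X)/\Fil^c$ for large $c$. A minimal model of that complex has rank $b$ in degree $i$. So $(\OC/p)^r$ is a subquotient of $(\OC/p)^b$. Since $\OC$ is a valuation ring, this forces $r\leq b$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}]
For large $i$, both sides of Theorem~\ref{degreewise} are periodic of period $2m$, through multiplication by $a_m$. The left side is then the dimension of $K(h)^{-i}(X(\bC))$.

Setting $a_m=1$ gives a formal group of height $h$ over $k$, which is isomorphic to $\Gh$. It also collapses the weights modulo $m$, and $\HP_n\simeq\HP_0[2n]$. Hence $\pi_j\HP^{\Gh}(X_k)$ is the sum of the periodic groups $\pi_i\HP_0^h(X_k)$ over the residues $i$ modulo $2m$ with the parity of $j$. Summing the inequalities over these residues gives the result.
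\end{proof}

\end{document}
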